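# Holomorphically Homogeneous Strictly Pseudoconvex Hypersurfaces in Complex Spaces of Arbitrary Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the locally homogeneous strictly pseudoconvex hypersurfaces of $\mathbb C^{n+1}$ for every $n$. Each of them is the graph of a potential of a locally homogeneous Kähler metric, or a Siegel-type hypersurface $\operatorname{Im}w-H(z,z)\in\Gamma$ over a linearly homogeneous locally convex hypersurface $\Gamma$, or a member of one of four explicit series. The series come from the twisted cubic, from Riemannian symmetric spaces of rank one, from bounded symmetric domains of rank at most two, and from symplectic representations of $\mathfrak{su}(1,p)$. The proof moves the hypersurface along its Reeb field in imaginary time until it collapses onto an orbit with large isotropy.

**Keywords:** homogeneous manifold, real hypersurface, strict pseudoconvexity, Lie algebra, Reeb field, convex cone.

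**Contents**

Introduction

1. Basic definitions and the algebraic form of the problem
2. Formulation of the homogeneity theorem in $\mathbb C^{n+1}$
3. Scheme of the proof: the focal orbit
4. The linear isotropy of the focal orbit
5. Homogeneous hypersurfaces with non-Lorentzian isotropy
6. The Lorentzian case and final conclusions

Appendix. The general list and its low-dimensional part

References

## Introduction

É. Cartan [1] listed the homogeneous real hypersurfaces of $\mathbb C^2$ in 1932. The list for $\mathbb C^3$ was obtained by Fels and Kaup [2], Doubrov, Medvedev and The [3], Kossovskiy and Loboda [4], and Loboda [5]; see also [6]. Its last part was found in [4, 5] by going through the five-dimensional Lie algebras one at a time. Fragments of this programme have been carried out in $\mathbb C^4$ [7]. As noted in [5], higher dimensions require other ideas.

In arbitrary dimension, descriptions are known under additional hypotheses. They cover compact homogeneous hypersurfaces [8–11], spherical ones [12], and special classes such as contact $(\kappa,\mu)$-spaces [13]. It is also known that homogeneous CR manifolds of a fixed dimension depend on finitely many parameters [14].

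Here we treat all strictly pseudoconvex (SPC) homogeneous hypersurfaces, with no restriction on the dimension, the group or the isotropy. The answer, Theorem 2.1, is a counterpart for hypersurfaces of the realization of homogeneous bounded domains as Siegel domains [15]. There are two large classes. The first belongs to the theory of homogeneous Kähler manifolds [16]. The second is given by linear data, as homogeneous Siegel domains are. Everything else is listed explicitly.

Beloshapka and Kossovskiy [17] obtained homogeneous hypersurfaces in $\mathbb C^3$ as orbits of the symmetry group of a submanifold of codimension two. We show that every homogeneous SPC hypersurface outside the Kähler class arises in this way from an orbit of higher codimension. The isotropy of that orbit is transitive on a locally convex hypersurface in the normal space. We analyse it by adapting Vinberg's method of idempotents [18] to a Lorentzian Hessian. The symmetry algebra is then recovered as a filtered deformation of a graded algebra, a point of view familiar from Tanaka theory.

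## 1. Basic definitions and the algebraic form of the problem

**Definition 1.** A germ $(M,o)$ of a real-analytic hypersurface in $\mathbb C^{n+1}$ is *homogeneous* if the values at $o$ of its symmetry algebra $\mathfrak g$ span $T_oM$. Here $\mathfrak g$ consists of all germs of holomorphic vector fields whose real parts are tangent to $M$.

Equivalent definitions are discussed in [19]. Let $\mathfrak q\subset\mathfrak g_{\mathbb C}$ consist of the fields vanishing at $o$, and put $\mathfrak h=\mathfrak q\cap\mathfrak g$. The *CR algebra* $(\mathfrak g,\mathfrak q)$ determines the germ: $M$ is the real orbit of the base point in the local quotient $G_{\mathbb C}/Q$ [20]. Passing to a transitive subalgebra does not change the germ.

An element of a Lie algebra is called *hyperbolic* if it acts diagonalizably over $\mathbb R$. A subalgebra is called *compact* if it acts by skew operators for some inner product.

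Let $M$ be homogeneous, SPC and nonspherical. Normalizing the length of the Chern–Moser tensor (the Cartan tensor if $n=1$) gives an invariant contact form, and hence an invariant Riemannian metric [21]. The value of this form at $o$ is a covector $\theta\in\mathfrak g^*$. Put
$$\omega(x,y)=\theta([x,y]),\qquad W=\ker\theta/\mathfrak h .$$
Then $W$ is symplectic, and $\mathfrak q/\mathfrak h_{\mathbb C}\subset W_{\mathbb C}$ is a Lagrangian subspace. It is *positive*, meaning that $i\omega(z,\bar z)>0$ on it. We use three elementary facts.

**(A)** The subalgebra $\mathfrak h$ is compact in $\mathfrak g$ and acts faithfully on $W$, because $\mathfrak g$ consists of Killing fields. So $\mathfrak h$ has no nonzero nilpotent or hyperbolic elements.

**(B)** We have $\ker\omega=\mathfrak h\oplus\mathbb R\xi$, where $\theta(\xi)=1$ and $\xi$ is orthogonal to $\mathfrak h$ for the Killing form. The *Reeb element* $\xi$ commutes with $\mathfrak h$. An ideal on which $\theta$ vanishes lies in $\mathfrak h$, and is therefore zero.

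**(C)** Every derivation of $\mathfrak g$ preserving $\mathfrak q$ belongs to $\operatorname{ad}\mathfrak h$. Indeed, it induces a symmetry of $M$ vanishing at $o$.

**Proposition 1.1.** *If $[\xi,\mathfrak q]\subset\mathfrak q$, then $M$ is equivalent to $\operatorname{Im}w=\Phi(z,\bar z)$, where $\Phi$ is a potential of a locally homogeneous Kähler metric. Otherwise $\mathfrak g$ has zero centre.*

*Proof.* In the first case (C) gives a central element in $\xi+\mathfrak h$. It is transversal to the complex tangent space, and we straighten it to $\partial/\partial w$. Then $M$ has the stated form. The fields of $\mathfrak g$ project to the $z$-space, where they change $\Phi$ by pluriharmonic functions. Conversely, a nonzero central element lies in $\ker\omega\setminus\mathfrak h$, which forces $[\xi,\mathfrak q]\subset\mathfrak q$. $\Box$

## 2. Formulation of the homogeneity theorem in $\mathbb C^{n+1}$

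We introduce six types of hypersurfaces.

**I. Kähler potentials.** These are the graphs $\operatorname{Im}w=\Phi(z,\bar z)$ of Proposition 1.1. The sphere is one of them.

**II. Siegel hypersurfaces.** Let $V$ be a real vector space with $\dim V\ge2$, let $E$ be a complex vector space, possibly zero, and let $H:E\times E\to V_{\mathbb C}$ be Hermitian. Let $\Gamma\subset V$ be a hypersurface with definite second fundamental form, transversal to the radius vector. Assume that $\Gamma$ is an orbit of a subgroup of $GL(E)\times GL(V)$ preserving $H$. Assume also that the vectors $H(z,z)$, $z\ne0$, point strictly to the convex side of $\Gamma$. The hypersurface is
$$\operatorname{Im}w-H(z,z)\in\Gamma,\qquad (z,w)\in E\times V_{\mathbb C}.\tag{2.1}$$

**III. The cubic series.** For $(\zeta,w_1,w_2,z)\in\mathbb C^3\times\mathbb C^{n-2}$, with $y=\operatorname{Im}\zeta$ and $v_j=\operatorname{Im}w_j$,
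$$v_2=|z|^2+3yv_1-2y^3+c\,(y^2-v_1)^{3/2},\qquad c>2.\tag{2.2}$$

**IV. Tubes over rank one spaces.** Let $G/C$ be a Riemannian symmetric space of rank one, compact or not, and let $\xi_0$ be an infinitesimal transvection at the base point. We take those $G$-orbits in $G_{\mathbb C}/C_{\mathbb C}$ through the points $\exp(it\xi_0)C_{\mathbb C}$ which are SPC hypersurfaces. For small $t\ne0$ they bound Grauert tubes; see [8, 22].

**V. The Hermitian series.** Let $\mathfrak g$ be the isometry algebra of a bounded symmetric domain of rank at most two:
$$\mathfrak{su}(1,p),\quad \mathfrak{su}(1,p)\oplus\mathfrak{su}(1,q),\quad \mathfrak{so}(2,m-1),\quad \mathfrak{su}(2,q),\quad \mathfrak{so}^*(10),\quad \mathfrak e_{6(-14)}.\tag{2.3}$$
A maximal subdomain of tube type has algebra $\mathfrak s\cong\mathfrak{so}(2,m-1)$, where $m=2,3,m,5,7,9$ respectively. Let $\mathfrak u$ be the centralizer of $\mathfrak s$, and let $E$ be the orthogonal complement of $\mathfrak s\oplus\mathfrak u$. Let $Z_0\in\mathfrak g$ and $\xi_0\in\mathfrak s$ define the complex structures of the domain and the subdomain. Then $Z_0-\xi_0$ is central in $\mathfrak u$, and $J=2\operatorname{ad}(Z_0-\xi_0)$ is a complex structure on $E$. The series consists of the SPC hypersurfaces with CR algebras
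$$\big(\mathfrak g,\ e^{it\operatorname{ad}\xi_0}\mathfrak p\big),\qquad \mathfrak p=(\mathfrak{so}(1,m-1)\oplus\mathfrak u)_{\mathbb C}\oplus E^{0,1}.\tag{2.4}$$

**VI. The mixed series.** Let $T$ be a holomorphic map from the unit ball $B^p$ to the Siegel half-space of genus $\ell\ge0$. Assume that $T$ is equivariant for a homomorphism $\mathfrak{su}(1,p)\to\mathfrak{sp}(2\ell,\mathbb R)$, possibly zero. Such maps are classified in [23]. For $z\in B^p$, $X\in\mathbb C^p\setminus0$, $u\in\mathbb C^\ell$ and $w\in\mathbb C$, the equation is
$$\operatorname{Im}\Big(w+\frac{\langle X,z\rangle}{1-|z|^2}\Big)=\alpha\|X\|_z+(\operatorname{Im}u)^t(\operatorname{Im}T(z))^{-1}\operatorname{Im}u,\qquad\alpha>1,\tag{2.5}$$
where
$$\|X\|_z^2=\frac{|X|^2}{1-|z|^2}+\frac{|\langle X,z\rangle|^2}{(1-|z|^2)^2}.$$

**THEOREM 2.1.** *A germ of a real-analytic hypersurface in $\mathbb C^{n+1}$, $n\ge1$, is homogeneous and strictly pseudoconvex if and only if it is holomorphically equivalent to a hypersurface of one of the types* I–VI.

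**Remark 1.** The types overlap; for example, the sphere is also of type II. We do not determine all coincidences. Nor do we enumerate the linear data in II, which include those of all homogeneous Siegel domains of rank at least two.

**Remark 2.** For $n=2$ the series III belongs to the family studied in [17]. The spaces of type V with $\mathfrak g=\mathfrak{so}(2,m-1)$ appear in [13]. The complex spaces in (2.4) are of rank one in the sense of Akhiezer [24], and orbits of their compact forms occur in [9, 10].

**Proposition 2.2.** *The hypersurfaces* I–VI *are homogeneous and SPC. In* (2.4) *the SPC condition holds on an open half-line of values of $t$.*

*Proof.* In type I, a holomorphic Killing field changes $\Phi$ by a pluriharmonic function, so it lifts to the graph.

In type II, the linear group and the translations of the quadric $\operatorname{Im}w=H(z,z)$ act transitively together. At $z=0$ the Levi form is the sum of the second fundamental form of $\Gamma$ and the normal component of $H$.

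In type III, the functions
$$\rho_1=y^2-v_1,\qquad \rho_2=v_2-|z|^2-3yv_1+2y^3\tag{2.6}$$
are invariant under real translations of $\zeta,w_1,w_2$, under Heisenberg translations of $(z,w_2)$, and under
$$(\zeta,w_1,w_2)\mapsto(\zeta+is,\ w_1+2s\zeta+is^2,\ w_2+3sw_1+3s^2\zeta+is^3).$$
They have weights $2$ and $3$ for a dilation. This gives homogeneity. At $(y,v_1)=(0,-1)$ the Hessian in $(y,v_1)$ has diagonal entries $3c$, $3c/4$ and off-diagonal entry $3$. It is positive exactly for $c>2$.

Type IV needs no proof.

In type V, $E^{0,1}$ is abelian because $Z_0-\xi_0$ commutes with $\mathfrak s\oplus\mathfrak u\supset[E,E]$. So $\mathfrak p$ is a subalgebra. Put $\theta=B(\xi_0,\cdot)$, where $B$ is the invariant form that restricts to the Killing form of $\mathfrak s$. By the description of restricted roots in [25], $J=2\operatorname{ad}\xi_0$ on the noncompact part of $E$ and $J=-2\operatorname{ad}\xi_0$ on the compact part. Hence
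$$\omega(z,Jz)=B([\xi_0,z],Jz)>0 .$$
This part of the Levi form does not depend on $t$. The remaining part is $\sinh 2t$ times a definite form on $\mathfrak{so}(1,m-1)/\mathfrak{so}(m-1)$.

In type VI, let $Y$ be the space of pairs $(\Pi,\varphi)$, where $\Pi\subset\mathbb{CP}^p$ is a line and $\varphi:\Pi\to\mathbb{CP}^1$ is a projective isomorphism. The formula $\varphi(z+X/\zeta)=w+\zeta$ defines coordinates $(z,X,w)$ on $Y$. For $z\in B^p$, the circle $\varphi(\Pi\cap\partial B^p)$ has centre $w+\langle X,z\rangle/(1-|z|^2)$ and radius $\|X\|_z$. Thus for $\ell=0$ equation (2.5) defines an orbit of $SU(1,p)\times\operatorname{Aff}^+(\mathbb R)$.

For $\ell>0$ we add the standard action of the Jacobi group $Sp(2\ell,\mathbb R)\ltimes\mathrm{Heis}$ on $(T,u,w)$. It preserves $\operatorname{Im}w-(\operatorname{Im}u)^t(\operatorname{Im}T)^{-1}\operatorname{Im}u$, and the two cocycles in $w$ add. At $z=u=0$, $X=(1,0,\dots,0)$, the Levi form is the sum of a positive form in $u$ and of blocks in $(X_j,z_j)$. Each block has diagonal entries of the sign of $\alpha$ and determinant $(\alpha^2-1)/4$. $\Box$

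The rest of the paper proves the converse. By Proposition 1.1 we may assume that $M$ is nonspherical and that $[\xi,\mathfrak q]\not\subset\mathfrak q$.

## 3. Scheme of the proof: the focal orbit

**LEMMA 1.** *There is a real $t_0\neq0$ for which $\mathfrak p=e^{it_0\operatorname{ad}\xi}\mathfrak q$ has the following properties. The form $i\omega(z,\bar z)$ is nonnegative on $\mathfrak p$. The algebra $\mathfrak k=\mathfrak p\cap\mathfrak g$ is larger than $\mathfrak h$. The form $\theta([x,[x,\xi]])$ is definite on $\mathfrak k/\mathfrak h$.*

*Proof.* The spaces $\Lambda_\tau=e^{\tau\operatorname{ad}\xi}\mathfrak q/\mathfrak h_{\mathbb C}$, $\tau\in\mathbb C$, form a nonconstant entire curve of Lagrangians. Positive Lagrangians form a bounded domain, so by Liouville's theorem not all $\Lambda_\tau$ are positive. Positivity depends only on $\operatorname{Im}\tau$. Let $t_0$ be a finite endpoint of the interval of positivity containing $0$. The null space of the Hermitian form on a Lagrangian $\Lambda$ is $\Lambda\cap\bar\Lambda$. This gives the first two assertions.

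Choose a real Lagrangian splitting of $W$ in which $\Lambda_\tau$, for $\tau$ near $it_0$, is the graph of a symmetric matrix $Z(\tau)$. A nonzero $x\in\mathfrak k/\mathfrak h$ has the form $(v,Z(it_0)v)$ with $v$ real. The Hermitian form on $(v,Z(\tau)v)$ is a constant multiple of the harmonic function $\operatorname{Im}v^tZ(\tau)v$. It is positive on one side of the line $\operatorname{Im}\tau=t_0$ and vanishes at $it_0$. By Hopf's lemma its normal derivative there is nonzero. As $x$ lies in the null space, this derivative equals
$$\frac d{dt}\Big|_{t=0}i\,\omega\big(e^{it\operatorname{ad}\xi}x,\ e^{-it\operatorname{ad}\xi}x\big)=-2\theta([x,[x,\xi]]).\qquad\Box$$

We call the manifold with CR algebra $(\mathfrak g,\mathfrak p)$ the *focal orbit*. Put
$$\mathfrak e=(\mathfrak p+\bar{\mathfrak p})\cap\mathfrak g,\qquad E=\mathfrak e/\mathfrak k,\qquad V=\mathfrak g/\mathfrak e .$$
The $\mathfrak k$-module $E$ has an invariant complex structure $J$, with $E^{0,1}=\mathfrak p/\mathfrak k_{\mathbb C}$. The bracket induces an equivariant Hermitian map $H:E\times E\to V_{\mathbb C}$ with $\theta\circ H>0$. We regard $\theta$ as an element of $V^*$ and $\xi$ as an element of $V$.

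The space $\mathfrak e/\mathfrak h$ is the $\omega$-orthogonal complement of $\mathfrak k/\mathfrak h$ in $W$. Hence $\dim V=1+\dim\mathfrak k/\mathfrak h\ge2$. By Lemma 1,
$$\mathfrak k\xi=\ker\theta\subset V,\qquad \theta(A^2\xi)\ \text{ is a definite form in }A\in\mathfrak k/\mathfrak h.\tag{3.1}$$
Let $K\subset\operatorname{Aut}\mathfrak g$ be the connected group of $\mathfrak k$. Then $\Gamma=K\xi\subset V$ is a hypersurface with conormal $\theta$ and with the definite second fundamental form (3.1).

The filtration $\mathfrak k\subset\mathfrak e\subset\mathfrak g$ has associated graded algebra $\mathfrak k\ltimes(E\oplus V)$, in which $V$ commutes with $E\oplus V$. Let $\delta$ be its derivation equal to $0,\frac12,1$ on $\mathfrak k,E,V$.

**Definition 2.** The algebra $\mathfrak g$ is *split* if $\delta$ is induced by a derivation of $\mathfrak g$ preserving the filtration.

**Proposition 3.1.** *If $\mathfrak g$ is split, then $M$ is of type* II. *Otherwise $\operatorname{ad}\mathfrak k$ consists of all derivations preserving $\mathfrak p$, and in particular it is algebraic.*

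*Proof.* In the split case $(\mathfrak g,\mathfrak p)$ is the CR algebra of the quadric $\operatorname{Im}w=H(z,z)$ at the origin, with $K$ acting linearly. The derivation $\delta$ preserves $\mathbb R\theta$, so $\delta\xi=\xi$ and $\xi$ is a translation in $w$. Thus $\mathfrak q$ is the isotropy of a point $(0,\pm it_0\xi)$. Its orbit is (2.1), with $\Gamma$ replaced by $\pm t_0\Gamma$.

Let $\delta'$ be any derivation preserving $\mathfrak p$. By (3.1), $V^*=\theta\mathfrak k+\mathbb R\theta$. After subtracting an element of $\operatorname{ad}\mathfrak k$ we may therefore assume $\theta\delta'=c\theta$. By (B), $\delta'$ preserves $\mathfrak h$ and $\delta'\xi=c\xi$. If $c=0$, then $\delta'$ preserves $\mathfrak q$, and (C) applies.

If $c\ne0$, take $c=1$. Then $\delta'$ is skew for the definite form on $\mathfrak k/\mathfrak h$, and $\delta'-\frac12$ is skew for $\theta\circ H$. So its eigenvalues on $\mathfrak k/\mathfrak h$, $E$, $V$ have real parts $0,\frac12,1$. Its hyperbolic part acts on these spaces by the corresponding scalars. It therefore commutes with $\mathfrak h$, which acts faithfully on their sum. Thus $\mathfrak g$ is split. $\Box$

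From now on $\mathfrak k$ is algebraic. A case is finished as soon as $\mathfrak g$ is shown to be split.

## 4. The linear isotropy of the focal orbit

Put $L=\mathfrak k\oplus\mathbb R\delta$ and $\Omega=\mathbb R_+\Gamma$. The set of $c>0$ with $c\xi\in\Gamma$ is a proper semialgebraic subgroup of $\mathbb R_+$, so it is trivial. Hence there is an analytic semialgebraic function $F>0$ on $\Omega$, homogeneous of degree one and equal to $1$ on $\Gamma$. Its character and its logarithmic Hessian at $\xi$ are
$$\sigma(A)=\theta(A\xi),\qquad \beta(A\xi,v)=-\theta(Av)\qquad(A\in L,\ v\in V).\tag{4.1}$$
We have $\beta(\xi,\cdot)=-\theta$. There are two possibilities.

* *Concave case:* $\theta(A^2\xi)>0$ on $\mathfrak k/\mathfrak h$, and $\beta$ is negative definite.
* *Convex case:* $\theta(A^2\xi)<0$ on $\mathfrak k/\mathfrak h$, and $\beta$ is Lorentzian and positive on $\ker\theta$.

Accordingly, $F$ is strictly concave or strictly convex on nonradial segments.

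The arguments of this section about $V$ use only (3.1), the algebraicity of $\mathfrak k$, and the compactness of the stabilizer of $\xi$. We shall also apply them to subalgebras acting on subspaces of $V$. These hypotheses are symmetric under the exchange of $(V,\xi)$ and $(V^*,\theta)$.

### 4.1. Convexity

**LEMMA 2.** *The component $U$ of $\Omega\cap\{\theta>0\}$ containing $\xi$ is convex. In the concave case $\Omega$ is a convex cone without lines.*

*Proof.* In the hyperplane $\theta=1$, follow a ray from $\xi$ for as long as it stays in $\Omega$. Along it $|\log F|$ increases strictly. We claim that it tends to infinity.

An infinite ray is impossible in the concave case, and in the convex case the claim for it is clear. Suppose $\log F$ has a finite limit at a finite endpoint. The Puiseux expansion gives $F'=O(s^{\gamma-1})$ and $F''=O(s^{\gamma-2})$ with $\gamma>0$, where $s$ is the distance to the endpoint. So the segment has finite length in the metric $\pm d^2F/F+(dF/F)^2$. This metric is homogeneous, hence complete, and we have a contradiction.

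The sets $|\log F|\le c$ in the star-shaped region swept out by these rays are therefore compact. They are locally convex, hence convex. Their union is open and closed in $\Omega\cap\{\theta=1\}$, so it is the base of $U$. In the concave case this base contains no ray, so it is bounded. Then $U$ is closed in $\Omega$ and equals $\Omega$. $\Box$

### 4.2. Frames

**Definition 3.** A *frame* is a family of commuting hyperbolic elements $D_i\in L$ with sum $\delta$, together with decompositions $\xi=\sum\xi_i$ and $\theta=\sum\theta_i$, such that
$$\xi_i\ne0,\qquad D_i\xi_j=\delta_{ij}\xi_j,\qquad\theta_jD_i=\delta_{ij}\theta_j .$$

Let $\mathfrak t$ be the span of the $D_i$ and let $\lambda_i$ be the dual basis. Then
$$\sigma|_{\mathfrak t}=\sum s_i\lambda_i,\qquad \sum s_i=1,\qquad \beta(\xi_i,\xi_j)=-s_i\delta_{ij}.$$
In the concave case all $s_i$ are positive. In the convex case one is positive and the others are negative. We give the positive one the index $0$ and write $a=s_0$.

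A vector $A\in L$ of nonzero weight is nilpotent and lies in $\mathfrak k\setminus\mathfrak h$. So $\theta(A^2\xi)\ne0$. Also $\theta(H(z,z))\neq0$ for every nonzero $z\in E$. Hence
$$\text{the weights of }L\text{ have the form }\tfrac12(\lambda_i-\lambda_j),\quad\text{and those of }E\text{ have the form }\tfrac12\lambda_i.\tag{4.2}$$
Write $V_{ij}\subset V$ for the space of weight $\frac12(\lambda_i+\lambda_j)$.

Let $S\ni\delta$ be an algebraic subalgebra of $L$ with $S\xi=V$. Write $S_0$ for its space of weight zero and $S_{ij}$ for its space of weight $\frac12(\lambda_i-\lambda_j)$. A frame in $S$ is *ordered* if, for some linear order $\prec$ of the indices, $S=S_0\oplus\bigoplus_{i\prec j}S_{ij}$. For example, the frame $\{\delta\}$ is ordered.

**LEMMA 3.** *Every ordered frame in $S$ can be refined to one for which each $V_{ii}$ is irreducible under $S_0$. For an ordered frame, $V=\bigoplus_{i\preceq j}V_{ij}$, and $V_{ij}=S_{ij}\xi_j$ for $i\prec j$.*

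*Proof.* Let $A\in S_{ij}$ and $l\ne j$. Comparing weights gives $\theta(SA\xi_l)=0$, so $A\xi_l=0$. This proves the second assertion. It also shows that $S_0\xi=V':=\bigoplus V_{ii}$.

Suppose $V_{ll}$ is reducible, and let $N$ be a minimal $S_0$-submodule of it. Let $S_N$ be the subalgebra $\{A\in S_0:A\xi\in N\}$.

*The form $\beta$ is nondegenerate on $N$.* Otherwise its radical is a line $\mathbb Re$, with $e=A\xi$ and $\theta(e)\neq0$. Then $\theta A=0$ on $N$. For $A'\in S_N$ we get
$$\theta(A'Ae)=\theta([A',A]e)+\theta(AA'e)=0 .$$
Thus $Ae\in\mathbb Re\cap\ker\theta=0$. The nilpotent part of $A$ therefore also sends $\xi$ to $e$. But nilpotent elements of $L$ lie in $\mathfrak k=\ker\sigma$, which contradicts $\theta(e)\ne0$.

*Construction of an idempotent.* By (4.1), $\theta|_N\ne0$. Take $e\in N$ with $\beta(e,\cdot)=-\theta$ on $N$, and take $D\in S_N$ with $D\xi=e$. Then $\theta D=\theta$ on $N$, and $\theta(Ae)=\sigma(A)$ for $A\in S_N$. For such $A$,
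$$\theta(ADe)=\sigma([A,D])+\theta(DAe)=\theta(Ae).$$
Hence $De=e$. All these relations survive when $D$ is replaced by its hyperbolic part, and we make this replacement.

For any $A\in S_0$ we have $\theta(DA\xi)=\theta(Ae)$. Consequently
$$\theta(D^2A\xi)=\theta([D,A]e)+\theta(DAe)=\theta(Ae).$$
So $\theta D^2=\theta D$. Thus $\theta$ and $\xi$ have components only in the $D$-weights $0$ and $1$. The component $\theta-\theta D$ vanishes on $N$.

Let $A\in S_0$ have $D$-weight $\mu\ne0$. Since $A^2e\in N$, the inequality $\theta(A^2\xi)\ne0$ forces $\mu=\frac12$. It follows that the eigenspace of $D$ in $V'=S_0\xi$ for the eigenvalue $1$ lies in $N$. Also $e\neq\xi_l$, because $S_0\xi_l=V_{ll}$. Replacing $D_l$ by the pair $D,\ D_l-D$ gives a longer ordered frame. This process terminates. $\Box$

**LEMMA 4.** *In the convex case, suppose that $D_0\ne\delta$ is central in $L$. Let $V_a$ and $V_b$ be its eigenspaces for the eigenvalues $1$ and $0$. Then the component $P$ of $\{x\in V_b:\xi_0+x\in\Omega\}$ through $\xi-\xi_0$ is a $K$-invariant convex cone without lines.*

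*Proof.* The convex set $e^{-tD_0}U$ is the component of $\Omega\cap\{\theta_0+e^{-t}(\theta-\theta_0)>0\}$ containing the segment from $e^{-tD_0}\xi$ to $\xi$. Letting $t\to\infty$, we see that the component of $\Omega\cap\{\theta_0>0\}$ through $\xi$ is convex. It is invariant under the separate dilations of $V_a$ and $V_b$, so it is a product of two cones. Thus $P$ is convex and does not change when $\xi_0$ is moved slightly. This gives its invariance.

The form $\beta$ is positive on $V_b\subset\xi_0^\perp$. Hence $F(\xi_0+x)^{1/(1-a)}$ is positive on $P$ and strictly concave on nonradial segments. So $P$ contains no line. $\Box$

### 4.3. Three cases

**Proposition 4.1.** *One of the following holds.*

*(a) Compact case: $\Gamma$ is an ellipsoid centred at $0$.*

*(b) Vector case: we are in the situation of Lemma 4, with $\dim V_a\ge2$ and $D_0|_E=0$. The group $K$ is transitive on $P$ with compact stabilizers. Moreover $F(y+x)=Q_x(y)^{a/2}$ for positive quadratic forms $Q_x$ on $V_a$, $x\in P$.*

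*(c) Triangular case: there is a frame with $V=\bigoplus V_{ij}$ and $V_{ii}=\mathbb R\xi_i$. In the convex case it has the following additional property, where $i,j\ne0$:*
$$\text{if }\tfrac12(\lambda_i-\lambda_0)\text{ is a weight of }\mathfrak k,\text{ then no }\tfrac12(\lambda_0-\lambda_j)\text{ is, and }\tfrac12\lambda_0\text{ is not a weight of }E.\tag{4.3}$$

*Proof.* Apply Lemma 3 to $S=L$. The algebra $L_0$ acts completely reducibly on $V'=\bigoplus V_{ii}$ with compact kernel, so it is reductive.

*Convex case with $V$ irreducible.* A hyperbolic central element of $\mathfrak k$ acts as a scalar, and so it is zero. Thus $K$ preserves volume on $V$, and $\Gamma$ is a complete elliptic affine sphere centred at $0$. By Calabi's theorem [26] it is an ellipsoid. For curves this is elementary.

In the other convex cases write $V'=V_{00}\oplus V''$ and $\xi=\xi_0+\xi''$. Lemma 4, applied to $(L_0,V')$, gives an invariant convex cone without lines in $V''$.

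*Concave case, or convex case with $\dim V_{00}=1$.* The open orbit of $L_0$ in $V'$ is convex. So a maximal compact subgroup fixes a point of it, which we may take to be $\xi$. By the Iwasawa decomposition, a maximal triangular subalgebra $S_0\subset L_0$ satisfies $S_0\xi=V'$. Refine the frame in $S=S_0\oplus\bigoplus L_{ij}$. The new spaces $V_{ii}$ are lines, and in the convex case $D_0$ is unchanged.

It suffices to check (4.3) before the refinement. Suppose that $A'\in L_{i0}$ and $A\in L_{0j}$ are nonzero, so that $i\prec0\prec j$. By (4.2), $X=[A',A]$ commutes with $A$ and $A'$. Since $A'\xi_j=0$, we get
$$A'^2A^2\xi_j=2X^2\xi_j .$$
Here $A^2\xi_j$ is a negative multiple of $\xi_0$, and $\theta(A'^2\xi_0)<0$. So $\theta(X^2\xi)>0$, contrary to convexity.

Next, suppose $z\in E$ is nonzero and has weight $\frac12\lambda_0$. Then $H(z,z)$ is a positive multiple of $\xi_0$, while $A'^2H(z,z)=2H(A'z,A'z)$. Applying $\theta$ again gives a contradiction.

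*Convex case with $\dim V_{00}\ge2$.* Let $L'\subset L_0$ be the stabilizer of $\xi''$. It acts compactly on $V''$. So it is the sum of a compact ideal and the kernel of $L_0$ on $V''$. Thus $L'$ is reductive, and its hyperbolic central elements are central in $L_0$.

The pair $(L',V_{00})$ is again of convex type. An ordered frame in the reductive algebra $L'$ is central, so it acts on $V_{00}$ by scalars. By Lemma 3, $V_{00}$ is irreducible under $L'$. By the first case, the stabilizer of $\xi''$ in the group of $\mathfrak k\cap L_0$ is transitive on an ellipsoid in $V_{00}$. In particular some element $g$ of this stabilizer sends $\theta_0$ to $-\theta_0$.

For $A\in L_{0j}$, conjugation by $g$ changes the sign of $\theta(A^2\xi)=\theta_0(A^2\xi'')$. So $L_{0j}=0$. Dually, $L_{i0}=0$. In the same way, the positivity of $\theta\circ H$ excludes the weight $\frac12\lambda_0$ in $E$. Thus $D_0$ is central in $L$ and vanishes on $E$.

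Lemma 4 now applies to $(L,V)$. The stabilizer of $\xi''$ in $\mathfrak k$ is the compact algebra $\mathfrak k\cap L'$, and we obtain (b). $\Box$

## 5. Homogeneous hypersurfaces with non-Lorentzian isotropy

### 5.1. The compact and vector cases

**Proposition 5.1.** *In the compact case $M$ is of type* II *or* IV. *In the vector case $\mathfrak g$ is split.*

*Proof.* In the compact case $-\theta\in K\theta$, so $E=0$ and $\mathfrak p=\mathfrak k_{\mathbb C}$. The focal orbit $\operatorname{Int}(\mathfrak g)/K$ is a Riemannian manifold whose isotropy is transitive on directions. Such a manifold is Euclidean or symmetric of rank one [27, §8.12].

Pass to its full isometry algebra, which is the sum of $\mathfrak g$ and the stabilizer of the covector $\theta$. There $\xi$ differs from a transvection $\xi_0$ by an element of that stabilizer commuting with $\xi_0$. Hence $M$ is the orbit through $\exp(-it_0\xi_0)$ applied to the base point. It is the tube over a sphere, or it is of type IV.

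In the vector case, the element $D=\delta-D_0/a\in\mathfrak k$ acts on $\mathfrak k,V_a,E,V_b$ with eigenvalues $0,\varepsilon,\frac12,1$, where $\varepsilon=1-1/a\in(0,1)$. If $\varepsilon\ne\frac12$, we identify these spaces with eigenspaces in $\mathfrak g$. The only possible bracket absent from the graded algebra is $[V_a,V_a]\subset E$, for $\varepsilon=\frac14$. But $V_a$ commutes with $E$, and the bracket on $E$ is nondegenerate. So this bracket vanishes.

Now let $\varepsilon=\frac12$, that is, $a=2$. Suppose first that $\dim V_b=1$. Take for $V_a$ the centralizer of $E$ in the $\frac12$-eigenspace. Then $\mathfrak g$ acts affinely in coordinates $(z,\zeta,w)\in E\times(V_a)_{\mathbb C}\times\mathbb C$. It multiplies the functions
$$|\operatorname{Im}\zeta|^2,\qquad \operatorname{Im}w-|z|^2-c(\operatorname{Re}\zeta,\operatorname{Im}\zeta)$$
by the same character. Here $c$ is a multiple of the bracket on $V_a$. Hence $M$ is a hyperquadric, which is spherical and has been excluded.

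Let $\dim V_b>1$. We use Vinberg's normal decomposition of the homogeneous cone $P$ [18]. A maximal split torus of $K$ has a basis of characters $f_1,\dots,f_\rho$, with $\rho\ge2$ and the following properties.

* The weights of $V_b$ have the form $\frac12(f_i+f_j)$. Weight vectors in $\bar P$ have weights $f_i$.
* The spaces of weight $f_i$ are lines, and $P$ meets their sum in an orthant.
* The same statements hold for the dual cone, on which $K$ is also transitive.

The weights of $\mathfrak k$ lie in the lattice $\sum\frac12\mathbb Zf_i$. So do those of $E$: the covector $-\theta|_{V_b}$ lies in the dual cone, and therefore $-H(z,z)\in\bar P$.

Let $y\in V_a$ have weight $\frac12\sum p_if_i$. For $x$ in the orthant,
$$F(sy+x)=\mathrm{const}\cdot s^2\prod x_i^{-p_i}.$$
Homogeneity gives $\sum p_i=1$, and the Lorentzian signature gives $p_i>0$. So the weights of $V_a$ are outside the lattice. The corresponding weight spaces of $\mathfrak g$ form a $\mathfrak k$-invariant copy of $V_a$ commuting with $E$.

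Finally, $[V_a,V_a]$ is a submodule of $V_b$ having none of the weights $f_i$. It is annihilated by a covector from the dual cone, hence by an open set of covectors. So it is zero, and $\mathfrak g$ is split. $\Box$

### 5.2. The triangular case: preparation

Put $\mathfrak t_0=\mathfrak t\cap\mathfrak k$ and choose a $\mathfrak t_0$-invariant splitting $\mathfrak g=\mathfrak k\oplus E\oplus V$. The bracket is then a sum $c_0+\dots+c_4$. Here $c_0$ is the graded bracket, and $c_d$ lowers the $\delta$-degree by $d/2$. The algebra is split if $c_d=0$ for all $d>0$.

The tensor $c_d$ is $\mathfrak t_0$-invariant, so its $\mathfrak t$-weight is $-\frac d2\sigma$. By (4.2),
$$c_d\ne0\quad\Longrightarrow\quad ds_i\in\mathbb Z\ \text{ for all }i.\tag{5.1}$$

The *Lorentzian case* $(s_i)=(\frac12,\frac12)$ is left to Section 6. In all other cases no weight of $E$ or $V$ vanishes on $\mathfrak t_0$. The centralizer of $\mathfrak t_0$ in $\mathfrak g$ is then $\mathfrak t_0\oplus\mathfrak h_0$ with $\mathfrak h_0\subset\mathfrak h$.

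**LEMMA 5.** *Suppose $\mathfrak t_0$ contains all hyperbolic elements of its centralizer. Let $\mu\ne0$ be a weight of $\mathfrak t_0$ in $\mathfrak g$. Then either $\mathfrak g_\mu$ and $\mathfrak g_{-\mu}$ lie in the nilradical, or there is an $\mathfrak{sl}_2$-triple with members in $\mathfrak g_\mu$, $\mathfrak t_0$, $\mathfrak g_{-\mu}$. In the second case $\dim\mathfrak g_{c\mu}=\dim\mathfrak g_{-c\mu}$ for all $c$.*

*Proof.* There is a $\mathfrak t_0$-invariant Levi subalgebra [28]. If $\mu$ is one of its weights, apply the graded Jacobson–Morozov theorem. Otherwise $\mathfrak g_{\pm\mu}\subset[\mathfrak t_0,\operatorname{rad}\mathfrak g]$. $\Box$

Outside the Lorentzian case the first alternative gives $[\mathfrak g_\mu,\mathfrak g_{-\mu}]=0$, because $\mathfrak t_0\oplus\mathfrak h_0$ has no nonzero nilpotent elements.

### 5.3. The convex triangular case

**Proposition 5.2.** *In the convex triangular case, either $\mathfrak g$ is split or $M$ is of type* III.

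*Proof.* Number the frame by $0,\dots,r$. Call the eigenvalue of $2D_0$ the *charge*, and write it as a superscript:
$$\mathfrak k=\mathfrak k^{-1}\oplus\mathfrak k^0\oplus\mathfrak k^1,\qquad E=E^0\oplus E^1,\qquad V=V^0\oplus V^1\oplus\mathbb R\xi_0 .$$
The vector $\xi_0$ has charge $2$. A nonzero $c_d$, $d>0$, lowers the charge by the integer $da>d$. If $d(a-1)=1$, then (5.1) gives $r=1$. In that event $V^0=\mathbb R\xi_1$ and $\mathfrak k^0=\mathfrak t_0\oplus\mathfrak h_0$.

**Case 1: $\mathfrak k^{-1}\ne0$.** By (4.3), $\mathfrak k^1=E^1=0$. Counting degrees and charges leaves only the following components:
$$a=2,\ d=1:\qquad [\xi_0,E^0]\to V^0,\qquad[\xi_0,\mathfrak k^0]\to E^0;$$
$$a=\tfrac32,\ d=2:\qquad [\xi_0,V^1]\to V^0,\qquad[\xi_0,\mathfrak k^0]\to\mathfrak k^{-1}.$$
In both cases $r=1$, so $\mathfrak k^0$ acts semisimply. A $\mathfrak k^0$-invariant splitting removes the second component.

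The pairings $E^0\times E^0\to V^0$ and $\mathfrak k^{-1}\times V^1\to V^0$ are nondegenerate. So the first component is removed by adding to $\xi_0$ a unique element of $E^0$ or of $\mathfrak k^{-1}$, respectively. By uniqueness the new splitting is still $\mathfrak k^0$-invariant. Thus $\mathfrak g$ is split.

**Case 2: $\mathfrak k^{-1}=0$.** Now the charge can drop by at most $3$. So $(a,d)$ is $(2,1)$, $(\frac32,2)$ or $(3,1)$.

*Subcase 2.1: $a=2$.* A generator of $\mathfrak t_0$ grades $\mathfrak g$ as follows:
$$\mathfrak g_{-1}=\mathfrak k^1,\quad\mathfrak g_0=\mathfrak k^0,\quad\mathfrak g_1=E^1,\quad\mathfrak g_2=E^0\oplus\mathbb R\xi_0,\quad\mathfrak g_3=V^1,\quad\mathfrak g_4=\mathbb R\xi_1 .$$
Choose $\xi_0$ in the kernel of the skew form $\mathfrak g_2\times\mathfrak g_2\to\mathfrak g_4$. This kernel is a $\mathfrak g_0$-invariant line.

By Lemma 5, $[\mathfrak g_{-1},\mathfrak g_1]=0$. Since $\mathfrak g_3=[\mathfrak g_{-1},\mathfrak g_4]$, we also have $[\mathfrak g_1,\mathfrak g_3]=0$. By the Jacobi identity, $[\mathfrak g_1,\mathfrak g_1]$ and $[\mathfrak g_{-1},\mathfrak g_3]$ commute with $\mathfrak g_2$. So they lie in $\mathbb R\xi_0$.

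If $\mathfrak g_3=0$, nothing remains to be checked. Otherwise $\xi_0\in[\mathfrak g_{-1},\mathfrak g_3]$, so $\xi_0$ commutes with $\mathfrak g_1$. Then $[\mathfrak g_{-1},\xi_0]\subset\mathfrak g_1$ commutes with $\mathfrak g_1$ and therefore vanishes. Thus $c_1=0$.

*Subcase 2.2: $da=3$.* Put $I=\mathfrak k^1\oplus E^1\oplus V^1$. The only additional component of the bracket is $\phi=\operatorname{ad}\xi_0|_I$. The bracket on $I$ is $[x,y]=\omega_0(x,y)\xi_0$, with $\omega_0$ nondegenerate. The Jacobi identity reads
$$\omega_0(x,y)\phi(z)+\omega_0(y,z)\phi(x)+\omega_0(z,x)\phi(y)=0 .$$
Suppose $\phi\ne0$. Then $\dim I=2$, so $I=E^1$ or $I=\mathfrak k^1\oplus V^1$. In both cases $I$ and $\xi_0$ commute with $E^0$. Hence $\phi(I)\cap E^0=0$.

Let $I=\mathfrak k^1\oplus V^1$. For $a=3$ we have $\phi(\mathfrak k^1)\subset E^0$, so $\phi(\mathfrak k^1)=0$. For $a=\frac32$, the spaces $\mathfrak k^1$, $\mathbb R\xi_0$, $\mathbb R\xi_1$ have $\mathfrak t_0$-weights $-2,2,6$, and $-6$ is not a weight. So $\phi(\mathfrak k^1)=0$ by Lemma 5. In both cases $\phi$ also vanishes on $V^1=[\mathfrak k^1,\xi_1]$, which contradicts $\phi\neq0$.

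Thus $I=E^1\cong\mathbb C$. The value $a=\frac32$ would give $\phi(I)\subset E^0$. So $a=3$ and $\phi(I)\subset V^0$. This image is a nonzero ideal of weight $-\frac12\sum_{j\ge1}s_j\lambda_j$. By (B), $\theta$ does not vanish on it, so $r=1$.

We can now choose a basis $X,JX$ of $E^1$ with
$$[X,JX]\in\mathbb R\xi_0\setminus0,\qquad[X,\xi_0]\in\mathbb R\xi_1\setminus0,\qquad[JX,\xi_0]=0 .$$
The only other bracket in the ideal $E\oplus V$ is the Heisenberg bracket $E^0\times E^0\to\mathbb R\xi_1$. Hence $E\oplus V$, with its CR structure, is the algebra preserving the functions (2.6). The focal orbit is $\rho_1=\rho_2=0$, and $\mathfrak t_0$ is the dilation.

Since $\mathfrak k=\mathfrak t_0+\mathfrak h$, the hypersurface $M$ lies in $\rho_1=0$ or in $\rho_2=c|\rho_1|^{3/2}$. The first of these is Levi degenerate. The second has an indefinite Hessian in $(y,v_1)$ where $\rho_1<0$. Where $\rho_1>0$, it is SPC exactly for $c>2$ if $n>2$, and for $|c|>2$ if $n=2$. For $n=2$ the map $(\zeta,w_2)\mapsto(-\zeta,-w_2)$ changes the sign of $c$. We have obtained (2.2). $\Box$

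### 5.4. The concave case

**Proposition 5.3.** *In the concave non-Lorentzian case $\mathfrak g$ is split.*

*Proof.* By (5.1), $c_1=c_2=0$, and at most one of $c_3,c_4$ is nonzero. So the splitting is $\mathfrak k$-invariant.

**The component $c_4:\Lambda^2V\to\mathfrak k$.** Here $(\mathfrak k\oplus V,\mathfrak k)$ is a symmetric pair. The Killing form of $\mathfrak k\oplus V$ restricts on $V$ to a multiple of $F^2$. But $F(\sum x_i\xi_i)^2=\prod x_i^{2s_i}$ is not a polynomial. So this restriction is zero, and $V=[\mathfrak t_0,V]$ lies in the nilpotent radical of $\mathfrak k\oplus V$.

Thus $R=(\operatorname{ad}\xi)^2$ is nilpotent on $\ker\theta\subset V$. It is also self-adjoint for $\beta$, because $\beta(u',Ru)=-\omega(u',[\xi,u])$ is symmetric. So $R=0$. By equivariance, $[[u,x],x]=0$ for all $u,x\in V$. Polarization and the Jacobi identity give $[[V,V],V]=0$. Hence $[V,V]$ consists of nilpotent elements of $\mathfrak h$, and it vanishes.

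**The components $c_3:\Lambda^2V\to E$ and $c_3:E\times V\to\mathfrak k$.** We first show that $[\xi,V]=0$. Let $E_i$ be the space of weight $\frac12\lambda_i$. By the Jacobi identity,
$$\text{if }[u,v]\in E_i\text{ and }u,v\text{ commute with }E_i,\text{ then }[u,v]=0.\tag{5.2}$$

Let $(s_i)=(\frac13,\frac13,\frac13)$. By weights, the only possible bracket of $\xi_1$ with $V$ is $[\xi_1,V_{23}]\subset E_1$. Also $[\xi_1,E_1]=0$. The spaces $E_1$ and $V_{23}$ have opposite $\mathfrak t_0$-weights. Since $\lambda_1$ is a $\mathfrak t_0$-weight and $-\lambda_1$ is not, they commute by Lemma 5. So (5.2) applies. The same holds for $\xi_2$ and $\xi_3$.

Let $(s_i)=(\frac23,\frac13)$. A generator of $\mathfrak t_0$ has weights $1,-2$ on $E_1,E_2$, weights $2,-1,-4$ on $\xi_1,V_{12},\xi_2$, and weights $0,\pm3$ on $\mathfrak k$. By Lemma 5, spaces of opposite nonzero weights commute. So (5.2) gives $[\xi_1,\xi_2]=0$. Also $[\xi_2,V_{12}]=0$ by weights.

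By Lemma 3, $V_{12}$ equals $[\mathfrak k_3,\xi_2]$ or $[\mathfrak k_{-3},\xi_1]$. In the first case it commutes with $\xi_1$. In the second it commutes with $E_1$ and with $[\xi_1,E_1]\subset\mathfrak k_3$. Then $[\xi_1,V_{12}]\subset E_1$ commutes with $E_1$, and so it vanishes.

Thus $[\xi,V]=0$, and by equivariance $[V,V]=0$. The Jacobi identity now gives $[z,u]v=[z,v]u$ for $z\in E$ and $u,v\in V$. Hence
$$\beta([z,\xi]\xi,u)=-\theta([z,\xi]u)=-\theta([z,u]\xi)=0 .$$
By equivariance and polarization, $[E,V]$ acts trivially on $V$. So it lies in $\mathfrak h$. Its components of nonzero weight vanish by (A). Its components of weight zero vanish by the applications of Lemma 5 above. $\Box$

## 6. The Lorentzian case and final conclusions

Let $(s_1,s_2)=(\frac12,\frac12)$ and $m=\dim V$. The triangular group preserves a form $x_1x_2-|v|^2$ on $V=\mathbb R\xi_1\oplus V_{12}\oplus\mathbb R\xi_2$ up to the character $2\sigma$. So this form is $F^2$, and $\Gamma$ is a sheet of a hyperboloid.

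Grade $\mathfrak g$ by $D=2(D_1-D_2)\in\mathfrak k$, where $1\prec2$. The weights are $0,\pm2$ on $\mathfrak k$ and $V$, and $\pm1$ on $E$. We identify $E$ with $\mathfrak g_1\oplus\mathfrak g_{-1}$. The even part $\mathfrak g_{ev}$ satisfies
$$\mathfrak g_{ev}/\mathfrak k=V,\qquad\dim\mathfrak g_2=m-1,\qquad\mathfrak k_0=\mathbb RD\oplus\mathfrak h_0 .$$
The form $\omega$ is nondegenerate on each of $\mathfrak g_1$ and $\mathfrak g_{-1}$.

The pair $(\mathfrak g_{ev},\mathfrak k)$ defines a locally homogeneous Lorentzian manifold. Its sectional curvature is bounded on timelike planes, because $K$ is transitive on $\Gamma$. Such a manifold has constant curvature [29, Ch. 8, Prop. 28]. We obtain a homomorphism of $\mathfrak g_{ev}$ onto a subalgebra $\bar{\mathfrak g}$ of one of
$$\mathfrak i=\mathfrak{so}(1,m-1)\ltimes\mathbb R^m,\qquad\mathfrak i=\mathfrak{so}(1,m),\qquad\mathfrak i=\mathfrak{so}(2,m-1).$$
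Its kernel $\mathfrak u$ lies in $\mathfrak h$. The image contains $D$, all of $\mathfrak i_2$, and a nonzero element of $\mathfrak i_{-2}$.

### 6.1. Zero curvature

**Proposition 6.1.** *If the curvature is zero, then $\mathfrak g$ is split.*

*Proof.* If $\bar{\mathfrak g}_{-2}$ consists of translations, then it and $\mathfrak i_2$ generate all translations. Otherwise the linear parts generate $\mathfrak{so}(1,m-1)$ with $m\ge3$, and again $\bar{\mathfrak g}$ contains all translations.

Let $\mathfrak r$ be the radical of their preimage. The ideal $[\mathfrak g_{ev},\mathfrak r]$ acts nilpotently on $\mathfrak g$, so it meets $\mathfrak u$ trivially. It is thus an abelian ideal of $\mathfrak g_{ev}$ complementary to $\mathfrak k$, and we identify it with $V$. It is orthogonal to $\mathfrak g$ for the Killing form. Since $V=[\mathfrak k,V]$, it lies in the nilradical $\mathfrak n$ of $\mathfrak g$.

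Suppose first that $E\subset\mathfrak n$. Then $[\mathfrak g_{-1},\mathfrak g_1]\subset\mathfrak n\cap\mathfrak g_0\subset V$. By the Jacobi identity, $[\xi_1,\mathfrak g_{-1}]\subset\mathfrak g_1$ commutes with $\mathfrak g_1$, so it vanishes. The same argument applies to $\xi_2$. These two vectors generate the $\mathfrak k$-module $V$, so $[V,E]=0$. The $\mathfrak k$-component of $[E,E]$ then lies in $\mathfrak u\cap\mathfrak n=0$. Thus $\mathfrak g$ is split.

Suppose now that $E\not\subset\mathfrak n$. The hyperbolic elements of $\mathfrak g_0=\mathbb RD\oplus(\mathfrak h_0\ltimes V_{12})$ lie in $\mathbb RD$. So Lemma 5 gives an $\mathfrak{sl}_2$-triple with semisimple element $2D$, and $\dim\mathfrak g_{-2}=\dim\mathfrak g_2$. Under this triple, $\xi_1$ generates a five-dimensional module in $\mathfrak n$. Hence $V_{12}\ne0$, $m\ge3$, and $\mathfrak k=\mathfrak{so}(1,m-1)\oplus\mathfrak u$.

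Take a $\mathfrak k$-invariant Levi subalgebra $\mathfrak l$ containing $\mathfrak{so}(1,m-1)$ [28]. Its even part meets $V$ trivially, so it lies in $\mathfrak k$. The noncompact simple factor of $\mathfrak l$ therefore has real rank one, with roots $\pm1,\pm2$. Let $C$ be a maximal compact subgroup of this factor, compatible with $\mathfrak{so}(m-1)\subset\mathfrak{so}(1,m-1)$.

In the $\mathfrak l$-module $\operatorname{Ann}(\mathfrak k+\mathfrak l)\subset\mathfrak g^*$, the covector $\theta_1$ spans an extreme weight space. The centralizer of $D$ in $C$ is connected, so it fixes $\theta_1$. By the Cartan–Helgason theorem [30, Ch. V, Th. 4.1], an irreducible module whose highest vector is fixed by this centralizer has a nonzero $C$-fixed vector. Let $y$ be such a covector.

The group $C$ contains the automorphism $(-1)^D$, so $y$ vanishes on $E$. Thus $y\in V^*$. Being fixed by $\mathfrak{so}(m-1)$, it is timelike, and so it is $K$-conjugate to a multiple of $\theta$. The form $y([\cdot,\cdot])$ is therefore nondegenerate on $E$. But its kernel contains the nonzero odd part of the Lie algebra of $C$. This is a contradiction. $\Box$

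### 6.2. Nonzero curvature: semisimple algebras

Now $\mathfrak i$ is the conformal algebra of a Euclidean or Minkowski space $\mathfrak i_2\cong\mathfrak i_{-2}$. If $v\in\mathfrak i_{-2}$ is not null, then $(\operatorname{ad}v)^2$ maps $\mathfrak i_2$ onto $\mathfrak i_{-2}$. So there are two possibilities. Either $\bar{\mathfrak g}=\mathfrak i$, or $\mathfrak i=\mathfrak{so}(2,m-1)$ with $m\ge3$ and $\bar{\mathfrak g}_{-2}$ is a null line.

**Proposition 6.2.** *If $\bar{\mathfrak g}=\mathfrak i$, then $M$ is of type* IV *or* V.

*Proof.* Write $\mathfrak g_{ev}=\mathfrak s\oplus\mathfrak u$ with $\mathfrak s\cong\mathfrak i$. Then $\mathfrak k=\mathfrak{so}(1,m-1)\oplus\mathfrak u$. By (B), a graded ideal whose even part lies in $\mathfrak u$ is zero. So $\mathfrak g$ is semisimple and has no compact factors. Its real rank equals that of $\mathfrak s$, because $\mathfrak g_0\subset\mathfrak g_{ev}$.

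The transvection $\xi_0\in\mathfrak s$ in the direction of $\xi$ lies in $\ker\omega$. Hence $\mathfrak q=e^{it\operatorname{ad}\xi_0}\mathfrak p$ for some real $t$. It remains to determine $\mathfrak g$ and $J$. We use the standard tables of restricted roots [31, Ch. X].

In the de Sitter case $\mathfrak s=\mathfrak{so}(1,m)$, and $\mathfrak g$ has real rank one. So $\mathfrak g=\mathfrak s$, or $\mathfrak g$ is $\mathfrak{su}(1,p)$, $\mathfrak{sp}(1,p)$ or $\mathfrak f_{4(-20)}$, with $m=2,4,8$ respectively.

In the anti-de Sitter case $\mathfrak s=\mathfrak{so}(2,m-1)$. For $m=2$ we get $\mathfrak g=\mathfrak{su}(1,p)$. For $m\ge3$ the even restricted roots are $\pm\epsilon_1\pm\epsilon_2$, of multiplicity one, and $\pm\epsilon_i$, of multiplicity $m-3$. The odd roots take the values $\pm1$ on all Weyl conjugates of $D$, so they are among $\frac12(\pm\epsilon_1\pm\epsilon_2)$. These root data give exactly the list (2.3).

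In every case $E_{\mathbb C}$ is a multiplicity-free $\mathfrak k$-module. Its irreducible summands are listed below. Here $\Delta$ and $\Delta^\pm$ are the spin modules of $\mathfrak{so}(m,\mathbb C)$. Dual summands are distinguished by the centre of $\mathfrak u$.

| $\mathfrak g$ | summands of $E_{\mathbb C}$ |
|---|---|
| $\mathfrak{su}(1,p)$ | $\Delta^\pm\otimes\mathbb C^{p-1}$ and their duals |
| $\mathfrak{sp}(1,p)$ | $\Delta^\pm\otimes\mathbb C^{2p-2}$ |
| $\mathfrak f_{4(-20)}$ | $\Delta^\pm$ |
| $\mathfrak{su}(1,p)\oplus\mathfrak{su}(1,q)$ | $\Delta\otimes\mathbb C^{p-1}$, $\Delta\otimes\mathbb C^{q-1}$ and their duals |
| $\mathfrak{su}(2,q)$ | $\Delta\otimes\mathbb C^{q-2}$ and its dual |
| $\mathfrak{so}^*(10)$, $\mathfrak e_{6(-14)}$ | $\Delta$ and its dual |

So any two $\mathfrak k$-invariant complex structures on $E$ commute. If both are positive for $\omega$, they coincide. In the anti-de Sitter case, Proposition 2.2 therefore identifies $\mathfrak p$ with the algebra in (2.4).

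In the de Sitter case, normalize $\xi_0$ to be conjugate to $D$. Choose a compatible Cartan involution $\tau$ with $\tau\xi_0=-\xi_0$, whose fixed algebra $\mathfrak c$ contains the stabilizer in $\mathfrak s$ of the timelike vector $\xi\in\mathbb R^{1,m}$. The even part of $e^{\pm\frac{i\pi}4\operatorname{ad}\xi_0}\mathfrak c_{\mathbb C}$ is then $\mathfrak k_{\mathbb C}$.

If $[\xi_0,X]=X$, the Hermitian form on $e^{it\operatorname{ad}\xi_0}(X+\tau X)$ is a fixed multiple of $|X|^2\sin2t$. So for one choice of sign the odd part is a positive $\mathfrak k$-invariant Lagrangian. By uniqueness it is $E^{0,1}$. Hence $\mathfrak q=e^{it'\operatorname{ad}\xi_0}\mathfrak c_{\mathbb C}$ for a real $t'$, and $M$ is of type IV. $\Box$

### 6.3. Nonzero curvature: the mixed series

**Proposition 6.3.** *If $\bar{\mathfrak g}_{-2}$ is a null line, then $M$ is of type* VI.

*Proof.* *The even part.* Identify $\mathfrak i$ with $\Lambda^2\mathbb R^{2,m-1}$. Let $x_0\in\mathbb R^{2,m-1}$ be the base point, and let $n_\pm$ be the null eigenvectors of $D$. Write $\bar{\mathfrak g}_{-2}=\mathbb R\,n_-\wedge l$, and let $l'$ be the second null direction in the span of $x_0$ and $l$.

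The span of $n_\pm,l,l'$ has orthogonal algebra $\mathfrak{sl}_2'\oplus\mathfrak{sl}_2''$. The first factor is generated by $n_+\wedge l'$ and $n_-\wedge l$, so it lies in $\bar{\mathfrak g}$. Write $D=D'+Z$ according to this sum, and put $e=n_+\wedge l\in\mathfrak{sl}_2''$. Since $\bar{\mathfrak g}_0$ preserves the line $\bar{\mathfrak g}_{-2}$, we get
$$\bar{\mathfrak g}=(\mathfrak{sl}_2'\oplus\mathbb RZ\oplus\bar{\mathfrak c})\ltimes\big(\langle n_+,l\rangle\wedge\mathbb R^{m-3}\oplus\mathbb Re\big),\qquad\bar{\mathfrak c}\subset\mathfrak{so}(m-3).$$
The algebra $\mathfrak{sl}_2'$ and the elements $Z,e$ lift to $\mathfrak g$, because $\mathfrak g_{\pm2}\cong\bar{\mathfrak g}_{\pm2}$. The preimage of $\bar{\mathfrak c}$ lies in $\mathfrak h$. Let $\mathfrak g^{(j)}$ denote the eigenspaces of $Z$.

*The odd part.* On $E$ the eigenvalues of $D'+Z$ are $\pm1$. So $E^{(0)}$ is a sum of standard $\mathfrak{sl}_2'$-modules, and the rest of $E$ consists of trivial modules $E^{(\pm1)}\subset\mathfrak g_{\pm1}$. The bracket on $\mathfrak g_{-1}$ is nondegenerate and has values in $\mathfrak g_{-2}\subset\mathfrak{sl}_2'$. It follows that $E^{(-1)}=0$, and that the radical of $\mathfrak g^{(0)}$ has no odd part.

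Hence $\mathfrak g^{(0)}$ is reductive. Its noncompact simple factor has real rank one and a long root of multiplicity one. Thus
$$\mathfrak g=(\mathfrak{su}(1,p)\oplus\mathbb RZ\oplus\mathfrak c)\ltimes(\mathfrak g^{(1)}\oplus\mathbb Re),\qquad\mathfrak c\subset\mathfrak h,$$
where the second factor is a Heisenberg algebra. The covector $\theta$ vanishes on $\mathfrak g^{(1)}$.

*The CR structure.* The involution $(-1)^Z$ preserves $\theta$ and $\mathfrak k$. The space $\mathfrak k_2$ contains an element $x+e$ with $0\ne x\in\mathfrak{sl}_2'$. This element maps $\mathfrak g_{-1}$ complex-linearly onto $E^{(0)}\cap\mathfrak g_1$. So $E^{(0)}$ is $J$-invariant, and so is its $\omega$-orthogonal complement $E^{(1)}$. The involution therefore preserves $\mathfrak p$, $\xi$ and $\mathfrak q$. Omitting $\mathfrak c$, we obtain
$$\mathfrak q=\mathfrak q^+\oplus\Lambda,\qquad\mathfrak q^+\subset(\mathfrak{su}(1,p)\oplus\langle Z,e\rangle)_{\mathbb C},$$
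where $\Lambda\subset\mathfrak g^{(1)}_{\mathbb C}$ is a positive Lagrangian.

Let $\Pi\subset\mathbb{CP}^p$ be the line determined by $\mathfrak{sl}_2'=\mathfrak{su}(1,1)$. The space $E^{0,1}\cap E^{(0)}_{\mathbb C}$ is invariant under $\mathfrak u(p-1)\subset\mathfrak h$, $D$ and $x$. So it is the nilradical of the stabilizer of $\Pi$, after replacing $\mathbb C^{p+1}$ by its dual if necessary. Also, $\mathfrak k$ meets $\mathfrak{sl}_2'\oplus\langle Z,e\rangle$ in a diagonal Borel subalgebra.

Thus the part of $\mathfrak p$ fixed by the involution is, modulo $\mathfrak c$, the isotropy of a point of the space $Y$ from Proposition 2.2. The same is then true of $\mathfrak q^+$. Let $(\Pi,\varphi)$ be its point, and let $z=\varphi^{-1}(\infty)$. The orbit of this point is an SPC hypersurface in $Y$.

If $z\in\partial B^p$, this orbit is Levi degenerate. Suppose $z$ is outside the closed ball. For $p=1$ we exchange the two discs. For $p\ge2$ the orbit is given by (2.5) with $\ell=0$, some real $\alpha$, and the form $X_1\bar z_1-\sum_{j>1}X_j\bar z_j$ in place of $\langle X,z\rangle$. At $z=0$, $X=(1,0,\dots,0)$, its Levi form has the entries $\alpha/4$ and $-\alpha/2$ in the directions $X_1$ and $X_2$. So it is not definite.

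Hence we may assume $z\in B^p$. The orbit is then (2.5) with $\ell=0$ and $|\alpha|>1$. The change $(X,w)\mapsto(-X,-w)$ allows us to take $\alpha>1$.

Finally, $\Lambda$ is normalized by the projection of $\mathfrak q^+$ to $\mathfrak{sl}(p+1,\mathbb C)$. This projection is the stabilizer of the flag $z\in\Pi$. So $\Lambda$ defines an equivariant holomorphic map from the flags with $z\in B^p$ to the domain of positive Lagrangians. This map is constant on the compact fibres over $B^p$, and so it descends to a map $T$ as in type VI. The isotropy of (2.5) at a point with $u=0$ is exactly $\mathfrak q^+\oplus\Lambda$. $\Box$

### 6.4. Final conclusions

*Proof of Theorem 2.1.* Sufficiency is Proposition 2.2. For necessity, the sphere and the hypersurfaces of Proposition 1.1 are of type I. Every other homogeneous SPC hypersurface has a focal orbit. If $\mathfrak g$ is split, Proposition 3.1 gives type II. Otherwise Proposition 4.1 applies, and its cases are exhausted by Propositions 5.1–5.3 and 6.1–6.3. $\Box$

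Kossovskiy and Loboda [4] proved that a simply homogeneous SPC hypersurface in $\mathbb C^3$, that is, one with $\mathfrak h=0$, is a tube. Outside the Kähler class this holds in every higher dimension.

**Corollary.** *A simply homogeneous SPC hypersurface in $\mathbb C^{n+1}$, $n\ge2$, is of type* I *or is equivalent to the tube over an affinely homogeneous hypersurface of $\mathbb R^{n+1}$.*

*Proof.* In (2.1) and (2.2) the rotations $z\mapsto e^{is}z$ fix a point. So the variable $z$ is absent, and these hypersurfaces are tubes. Types IV and V have nonzero isotropy for $n\ge2$.

In Proposition 6.3, $\mathfrak h$ contains $\mathfrak u(p-1)$, so only $p=1$ remains. If $E\ne0$, then $J$ extended by zero is a nonzero derivation preserving $\mathfrak q$, which contradicts (C). If $E=0$, all of $\mathfrak{so}(2,m-1)$ acts on $M$, with nonzero isotropy $\mathfrak{so}(m-1)$. $\Box$

## Appendix. The general list and its low-dimensional part

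The last column uses the numbering of the seventeen families in [4, Theorem 2].

| Type | Focal orbit | In $\mathbb C^2$ | In $\mathbb C^3$ |
|---|---|---|---|
| I. Kähler potentials | none | the sphere | 1–5, 8 |
| II. Siegel hypersurfaces (2.1) | a quadric or a totally real plane | Cartan's tubes | 6, 7, 9, 12–15, 17 |
| III. Cubic series (2.2) | $\rho_1=\rho_2=0$ | none | 16 |
| IV. Tubes over rank one spaces | a Riemannian symmetric space | two projective families | among 10, 11 |
| V. Hermitian series (2.4) | contains anti-de Sitter space | the third projective family | among 10, 11 |
| VI. Mixed series (2.5) | contains a domain of anti-de Sitter space | none | already of type V |
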